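\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{trace}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}

\begin{document}

\title[Classical limit in a rough potential]{The classical limit in a typical rough potential is a Markov process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
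We determine the classical limit of the Schr\"odinger and von Neumann equations, in dimension $d\ge3$, when a potential with Lipschitz gradient is perturbed by a fixed, time independent Gaussian field of regularity $s\in(1,2)$. The force is then only H\"older continuous, with an exponent as small as one wishes. For each initial point with nonzero velocity, exactly one probability measure on the Newtonian trajectories depends locally on the potential. This measure governs the limit $\hbar\to0$ of pure and mixed states, for all times and without extraction of subsequences. It is a Dirac mass if $s\ge3/2$. If $s<3/2$ the trajectories branch at once, and the classical limit is an irreversible Markov semigroup which preserves the energy and the Liouville measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Schr\"odinger equation asks almost no regularity of the potential, whereas the Cauchy--Lipschitz theorem asks two derivatives. Between these two requirements lies a large class of quantum systems whose evolution is perfectly defined, and for which one does not know what the corresponding classical mechanics should be.

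Lions and Paul \cite{LP} showed that, for a $C^1$ potential, the limit points of the Wigner functions solve the Liouville equation. This does not identify them, since that equation may have many solutions. When the force has bounded variation, the DiPerna--Lions--Ambrosio theory provides a flow defined almost everywhere, and this flow is the classical limit for suitably spread mixtures or families of states \cite{AFFGP,FLP}. On the classical side, a flow has also been constructed for bounded forces in $H^{3/4}$ \cite{CJ}. For some explicit singularities, a well aimed wave packet is known to split between several trajectories \cite{AP,ED}. Eyink and Drivas call this quantum spontaneous stochasticity.

Golse and Paul \cite{GP} considered an arbitrary Lipschitz perturbation, of size $\epsilon$, of a $C^{1,1}$ potential. They proved that the classical limit of a localized state stays within $O(\sqrt\epsilon)$ of the unperturbed motion. As they point out, this leaves open what the limit is, in particular for pure states.

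\medskip
The present paper answers that question for typical rough perturbations. Here typical refers to a Gaussian measure with spectrum $|k|^{-d-2s}$ at high frequency, for any $s\in(1,2)$. The potential is drawn once, and depends neither on time nor on $\hbar$. We obtain three results.

\smallskip
-- Among all ways of putting a probability measure on the solutions of Newton's equation, only one is \emph{local}, in the sense that the motion inside a region depends only on the potential in that region.

-- Quantum mechanics selects this measure as $\hbar\to0$. So do mollification of the potential and vanishing noise.

-- The selected motion is deterministic if and only if $s\ge3/2$.

\smallskip
For $s<3/2$, the limit of the unitary group is therefore not a flow. It is a Markov semigroup which produces entropy, although no term of the equation dissipates. In kinetic limits such as \cite{KP80,EY}, irreversibility comes from rescaling the random medium together with the small parameter. Here the medium stays fixed, and the limit depends on its realization.

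\medskip
The closest earlier results concern passive tracers in fluids. Spontaneous stochasticity was discovered for velocity fields which are white in time \cite{BGK}, and the corresponding Markov kernels were constructed by Le Jan and Raimond \cite{LJR}. For Gaussian fields which are Markov in time, Komorowski and Peszat \cite{KP04} proved uniqueness in law of the zero noise limit. Luongo and Pappalettera \cite{LuP} have just obtained uniqueness of adapted solutions together with anomalous dissipation for such fields. For autonomous random fields, Colombo, Hess-Childs and Rowan \cite{CHR} prove uniqueness of trajectories, away from the zeros of the field, above the H\"older exponent $1/2$. They also construct special examples of nonuniqueness below it.

The selection principles just quoted rely on the renewal of the randomness in time. We have no such renewal: the particle may come back to a place where it has already been. Moreover a wave function has no trajectory, and two of its branches might meet again and interfere. The first difficulty is handled by the notion of locality and by Liouville's theorem. For the second one, we attach to the particle quantum clocks which record the time spent in each region of space. By the Cameron--Martin theorem, their back reaction disappears in the randomness of the potential, and their readings provide the missing trajectory.

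Several tools are borrowed. Viewing a homogeneous noise from the moving particle is classical in the theory of passive tracers \cite{KP04}. The use of a space coordinate as a time appears in \cite{CHR}, and the avoidance of self-intersections for $d\ge3$ goes back to \cite{KP80}. Our locality is modelled on the local sets of \cite{SS}. The corrector in Section \ref{secbranch} is an instance of the perturbed test function method, also used in \cite{LuP}, and the clocks are von Neumann pointers.

The results are stated for pure states in Section \ref{secmain}, their consequences in Section \ref{secappl}, and their extension to mixed states in Section \ref{secmixed}. Sections \ref{secselect} to \ref{seccor} contain the proofs.

\section{Main results}\label{secmain}

Let $d\ge3$ and $1<s<2$. Let $\phi$ be a real radial $C^\infty$ function, compactly supported in the open unit ball of $\bR^d$, with $\int\phi\ne0$. Let $\xi$ be a white noise on $\bR^d\times(0,1)$, defined on its canonical probability space $(\Omega,\bP)$. All $\sigma$-algebras are completed. We set
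\begin{equation}\label{defU}
U(x):=\int_{\bR^d\times(0,1)}r^{s-\frac{d+1}2}\,\phi\Big(\frac{x-c}r\Big)\,\xi(dc,dr).
\end{equation}
This is a stationary isotropic Gaussian field, with spectral density
\begin{equation}\label{spec}
\int_0^1r^{2s+d-1}|\hat\phi(rk)|^2dr\asymp(1+|k|)^{-d-2s}.
\end{equation}
It is the fractional Gaussian field of index $s$, with its scales larger than one removed. Almost surely $\nabla U$ is locally H\"older continuous of every order less than $s-1$, and of no higher order. Since $\phi$ is not normalized, the perturbation may be as weak as one wishes.

Fix a nonrandom $V_0\in C^{1,1}_{loc}(\bR^d)$ with $|\nabla V_0(x)|\le C(1+|x|)$, and set
$$
V:=V_0+U,\qquad \cH:=-\tfrac12\hbar^2\Delta+V,\qquad H(x,v):=\tfrac12|v|^2+V(x).
$$
Almost surely $\nabla V$ grows at most linearly, so that $\cH$ is essentially self-adjoint on $C_c^\infty(\bR^d)$. A \emph{trajectory} is a solution on $[0,T]$ of
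\begin{equation}\label{newton}
\ddot X_t=-\nabla V(X_t),
\end{equation}
and we write $Z_t=(X_t,\dot X_t)$. Trajectories exist by Peano's theorem, and they conserve $H$.

\begin{Def}\label{deflocal}
A \emph{statistical solution} issued from $z\in\bR^{2d}$ is a random probability measure $\Pi$ on $C^1([0,T];\bR^d)$ which is almost surely carried by the trajectories with $Z_0=z$. It is \emph{local} if, for each $t\le T$, each open set $O\subset\bR^d$ and each bounded Borel function $\Phi$, the random variable
$$
\int\Phi(X|_{[0,t]})\,\one_{X([0,t])\subset O}\,\Pi(dX)
$$
is measurable with respect to $V|_O$.
\end{Def}

\begin{Thm}\label{select}
For each $z=(x,v)$ with $v\ne0$ and each $T>0$, there is exactly one local statistical solution $K_z$ issued from $z$, up to a $\bP$-null set. These solutions are consistent as $T$ varies, and can be chosen jointly measurable in $(z,\omega)$.

Let $P_t\mu$ denote the law of $Z_t$ under $\int K_z\,\mu(dz)$. Almost surely, the operators $P_t$ preserve the Lebesgue measure and form a strongly continuous contraction semigroup on $L^2(\bR^{2d})$. Moreover $P_t^*=\cR P_t\cR$, where $\cR f(x,v)=f(x,-v)$.
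\end{Thm}

Recall that the Wigner function of $\psi\in L^2(\bR^d)$ is
$$
W_\hbar[\psi](x,v)=\frac1{(2\pi)^d}\int_{\bR^d}e^{-iv\cdot y}\,\psi(x+\tfrac12\hbar y)\overline{\psi(x-\tfrac12\hbar y)}\,dy .
$$

\begin{Thm}\label{limit}
Let $\psi^{in}_\hbar$ be nonrandom unit vectors of $L^2(\bR^d)$. Assume that $W_\hbar[\psi_\hbar^{in}]$ converges in $\mathcal S'$ to a probability measure $\mu$ with $\mu(\{v=0\})=0$. Let $\psi_\hbar(t)=e^{-it\cH/\hbar}\psi^{in}_\hbar$. Then, for every $t\ge0$ and $f\in\mathcal S(\bR^{2d})$,
\begin{equation}\label{conv}
\int f\,W_\hbar[\psi_\hbar(t)]\,dxdv\longrightarrow\int f\,d(P_t\mu)\qquad\text{as }\hbar\to0,
\end{equation}
in the following senses:
\begin{enumerate}
\item weakly in $L^2(\Omega)$, with no further assumption;
\item strongly in $L^2(\Omega)$, hence in probability, if the position marginal of $\mu$ has no atom.
\end{enumerate}
\end{Thm}

In (2) there is no averaging, either over the potential or over the initial state. That case contains all WKB states $Ae^{iS/\hbar}$ with $\|A\|_{L^2}=1$, $S\in C^1$ and $\nabla S\neq0$ almost everywhere. In both cases the limit depends on the initial states only through $\mu$.

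\begin{Thm}\label{branch}
Let $z=(x,v)$ with $v\neq0$.
\begin{enumerate}
\item Let $s<3/2$. Almost surely, for $K_z\otimes K_z$-almost every pair $(X,X')$, the two curves have no common point other than $x$, and
\begin{equation}\label{rich}
\int_0^T|X_t-X'_t|^{-\beta}dt<\infty\qquad\text{for all }0<\beta<1-\tfrac{2s}3 .
\end{equation}
In particular, almost surely, $P_t\delta_z$ has no atom for any $t>0$.
\item Let $s\ge3/2$. Then $K_z$ is almost surely a Dirac mass.
\end{enumerate}
\end{Thm}

The exponent in \eqref{rich} corresponds to a separation of Richardson type, of order $t^{3/(3-2s)}$. By Theorems \ref{select} and \ref{branch}, for $s<3/2$ no local rule can pick a single trajectory out of those issued from $z$.

\begin{Rmk}
We do not treat $d=2$, where trajectories can cross themselves, nor $s\le1$, nor particles initially at rest. When $s<3/2$ and $\mu$ is a Dirac mass, we prove \eqref{conv} only in the sense (1).
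\end{Rmk}

\section{Applications to irreversibility and to coherent states}\label{secappl}

Let $\Ent(f)=-\int f\log f$ denote the entropy of a probability density on $\bR^{2d}$.

\begin{Cor}\label{irrev}
Let $s<3/2$. Almost surely, $P_t$ is not an isometry of $L^2$ for any $t>0$. For every $t>0$ and $\delta\in(0,1)$ there is a nonrandom cube $Q\subset\bR^{2d}$ such that $f=\one_Q/|Q|$ satisfies
$$
\bE\|P_tf\|_{L^2}^2\le\delta\|f\|_{L^2}^2,\qquad \bE\Ent(P_tf)\ge\Ent(f)+\log\tfrac1\delta .
$$
\end{Cor}

Consider Loschmidt's experiment: evolve for a time $t$, reverse the velocities, evolve again, and reverse again. For every $\hbar>0$ this restores the initial state. For the limit dynamics it gives the operator $\cR P_t\cR P_t=P_t^*P_t\ne I$.

Next let $\widetilde W_\hbar=e^{\hbar\Delta_{x,v}/4}W_\hbar$ be the Husimi function, which is a probability density.

\begin{Cor}\label{coherent}
Assume that $\mu=\delta_z$ in Theorem \ref{limit}, as for a coherent state, and let $t>0$. If $s\ge3/2$, then $\widetilde W_\hbar[\psi_\hbar(t)]$ converges narrowly, in probability, to the Dirac mass $P_t\delta_z$. If $s<3/2$, then for every random point $z^\star(\omega)$,
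$$
\lim_{\rho\to0}\ \limsup_{\hbar\to0}\ \bE\int_{|z'-z^\star|\le\rho}\widetilde W_\hbar[\psi_\hbar(t)](z')\,dz'=0 .
$$
\end{Cor}

Thus, below the threshold, no fixed classical trajectory carries a positive fraction of the wave packet, wherever the packet is launched. Finally, the semigroup $P_t$ is also the limit of the usual classical regularizations.

\begin{Cor}\label{univ}
Both conclusions of Theorem \ref{limit} remain true, as $\delta\to0$, if the Wigner function is replaced by the law of $Z_t$ given $V$, with $Z_0$ of law $\mu$, for either of the following systems:
\begin{enumerate}
\item Newton's equation in the potential $V*\varrho_\delta$, where $\varrho_\delta$ is any compactly supported mollifier;
\item the Langevin equation $d\dot X_t=-\nabla V(X_t)dt+\delta\,d\mathsf B_t$, where $\mathsf B$ is an independent Brownian motion.
\end{enumerate}
\end{Cor}

\section{The case of mixed states}\label{secmixed}

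The Wigner function of a density operator $R=\sum\lambda_i|\psi_i\rangle\langle\psi_i|$ is $W_\hbar[R]=\sum\lambda_iW_\hbar[\psi_i]$.

\begin{Thm}\label{mixed}
Theorem \ref{limit} holds for the solutions of the von Neumann equation $i\hbar\partial_tR_\hbar=[\cH,R_\hbar]$, for any nonrandom initial density operators such that $W_\hbar[R_\hbar^{in}]\to\mu$.
\end{Thm}

No bound on the operator norm or on the Hilbert--Schmidt norm of $R^{in}_\hbar$ is needed. As an example, let $R_\hbar^{in}$ be the mixture of coherent states with the density $f$ of Corollary \ref{irrev}. The norm $\|W_\hbar[R_\hbar(t)]\|_{L^2}$ is independent of $t$ and tends to $\|f\|_{L^2}$. On average, the limit at time $t$ retains at most a fraction $\delta$ of its square.

\section{Proof of Theorem \ref{select}}\label{secselect}

\subsection{Preliminaries}

Restrict the integral \eqref{defU} to $2^{-j-1}<r\le2^{-j}$ and to a given nonrandom set of points $(c,r)$, and call the result $U_j$. On each compact set,
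\begin{equation}\label{dyadic}
|\nabla^iU_j|\le C(\omega)(1+j)2^{-j(s-i)},\qquad i=0,1,2,\quad j\ge0,
\end{equation}
where $C(\omega)$ has moments of all orders. This follows from the Sobolev inequality on cubes of side $2^{-j}$, Gaussian tails and a union bound. By stationarity, $\nabla U$ and its partial sums grow at most linearly, uniformly.

We use the compactness theorem for Young measures \cite{CRV}, in the following form. Let $\Pi_k$ be random probability measures on a Polish space, with $\bE\Pi_k$ tight. Then a subsequence converges \emph{stably} to a random probability measure $\Pi$. This means that
$$
\bE\,\Pi_k(\Phi(\omega,\cdot))\to\bE\,\Pi(\Phi(\omega,\cdot))
$$
for every bounded measurable $\Phi$ which is continuous in its second argument. If $\Phi\ge0$ is only lower semicontinuous in that argument, the right side is at most the lower limit of the left side. In particular $\Pi_k(\Phi)\to\Pi(\Phi)$ weakly in $L^2(\Omega)$ for nonrandom bounded continuous $\Phi$.

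Locality can be tested on continuous functions $\Phi$ which vanish unless $X([0,t])$ lies in a fixed compact subset of $O$. Measurability with respect to a given $\sigma$-algebra is preserved by weak limits in $L^2(\Omega)$. Hence locality passes to stable limits. For the same reason, every stable limit of the Dirac masses on the trajectories of $V*\varrho_\delta$ issued from $z$ is a local statistical solution. This proves existence.

For $A\subset\bR^d$, let $\cF(A)$ be generated by the noise on $\{(c,r):\dist(c,A)<r\}$. Then $V|_A$ is $\cF(A)$-measurable. Since $\{\dist(c,A)=r\}$ is Lebesgue null, $\cF(A)$ is the intersection of the $\cF(O)$ over the $\delta$-neighbourhoods $O$ of $A$. From now on, \emph{local} means that the variables in Definition \ref{deflocal} are $\cF(O)$-measurable. We prove uniqueness in this larger class.

We shall also need a second particle. A \emph{marked solution} is a random probability measure $\Pi$ on pairs $(\Gamma,X)$. Here $X$ is a trajectory issued from $z$, and the mark $\Gamma$ is either empty or a $C^1$ curve defined on $[0,T]$. Set
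$$
S_t:=\Gamma([0,T])\cup X([0,t]).
$$
Let $\zeta$ be the first time $t\le T$ at which
$$
\dot X_t=0\qquad\text{or}\qquad X_t\in\Gamma([0,T])\cup X([0,t)),
$$
with $\zeta=\infty$ if there is none. The infimum is attained, because $X$ is injective near any time at which $\dot X\neq0$. We call $\Pi$ \emph{weakly local} if, for all $t,O,\Phi$,
\begin{equation}\label{weakloc}
\Pi\big(\Phi(\Gamma,X|_{[0,t]})\,\one_{t<\zeta,\ S_t\subset O}\big)\quad\text{is $\cF(O)$-measurable.}
\end{equation}
The product of two local solutions is a weakly local marked solution.

Property \eqref{weakloc} extends to stopping times of the path filtration, in which $\Gamma$ is known from the start: approximate them from above by stopping times with finitely many values. It then extends to closed sets in place of $O$.

Conversely, countably many triples $(t,O,\Phi)$ suffice to check it. Hence, if a random measure with a nonrandom law of initial points is local, or weakly local, then so are almost all of its conditional measures given the initial points.

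\subsection{Crossing a box}\label{secbox}

Put $n=d-1$. In an orthonormal frame, write positions as $(a,Y)\in\bR\times\bR^n$ and velocities as $(u,p)$. A \emph{box} is a set
$$
B=\{0<a<\ell,\ |Y|<5\ell\},\qquad\ell\in\mathbf Q\cap(0,\tfrac14].
$$
We use a countable dense family of frames, containing one with origin $x$ and first axis directed along $v$. A constant $\theta_0\in(0,1)$, depending only on $\phi,s,d$, is fixed in Lemma \ref{ac} below.

Let $t^-$ be the first time at which $X$ meets $\bar B$. The \emph{entrance is good}, an event denoted by $G_B$, if $t^-<\zeta\wedge T$, if $\Gamma$ avoids $\bar B$, and if at time $t^-$
$$
a=0,\qquad|Y|<\ell,\qquad u>\ell,\qquad|p|<\theta_0u .
$$
The trajectory then continues as a graph $Y(a)$, with slope $\theta=p/u$ and
\begin{equation}\label{graph}
Y'=p/u,\qquad (u,p)'=-\nabla V(a,Y)/u .
\end{equation}
We stop it at the first value $a^*$ for which $a=\ell$, $u=\ell$, $|\theta|=\theta_0$ or $t=T$. Let $t^+$ be the corresponding time. Then $t^+<\zeta$, and $|Y|<2\ell$ on $[0,a^*]$. We keep $Y$ constant after $a^*$. The crossing is \emph{complete} if $a=\ell$ is the only one of the four equalities which holds at $a^*$.

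If $0<t<\zeta$ and $t\le T$, there are arbitrarily small boxes with good entrance such that $t^-<t$, and such that $t^+>t$ or $t^+=T$. Indeed $X$ is $C^1$ with $\dot X_t\ne0$, and $X_t$ belongs neither to the mark nor to the earlier part of the curve. If $t<T$, the crossing can be taken complete.

Write the centres in \eqref{defU} as $c=(b+r,\eta)$. The \emph{inner noise} $\xi^B$ is the restriction of $\xi$ to
$$
b>0,\qquad b+2r<\ell,\qquad|\eta|<4\ell,
$$
and the \emph{outer noise} $\xi^o$ is the rest. Accordingly $V=U^B+V^o$. The ball attached to an inner point $(b,\eta,r)$ lies in $B\cap\{a>b\}$. An outer ball containing a point $(a,Y)\in B$ with $|Y|\le2\ell$ has radius at least $\frac12\min(a,\ell-a)$. Fix $s'\in(1,s)$. By \eqref{dyadic}, for such points,
\begin{equation}\label{outer}
|\nabla V^o|\le C^o,\qquad|\nabla^2V^o|\le C^om(a),\qquad m(a):=\min(a,\ell-a)^{s'-2}.
\end{equation}
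Here $C^o$ is a finite function of $\xi^o$, and $m$ is integrable.

Let $\Pi$ be weakly local. We work under the probability $\bP(d\omega)\Pi^\omega(d\Gamma,dX)$ conditioned on $G_B$. Let $\cG_a$ be generated by $\xi^o$, by the inner noise with $b\le a$, by $\Gamma$, and by $X$ up to the time at which the graph reaches $a\wedge a^*$.

Until that time, $\Gamma$ and $X$ stay in the closed set $\bR^d\setminus(B\cap\{x_1>a\})$. By \eqref{weakloc}, their law under $\Pi^\omega$, restricted to $G_B$, does not depend on the inner noise with $b>a$. That noise is therefore independent of $\cG_a$. In other words, \emph{$\xi^B$ is a cylindrical Wiener process in the variable $b$ for the filtration $(\cG_b)$, and $Y$ is adapted.} We extend $\xi^B$ to all $\eta\in\bR^n$ by an independent noise, which does not affect the region $|Y|\le2\ell$.

\begin{Lem}\label{pathwise}
Let $\xi'$ be a white noise on $\{b>0,\ r>0,\ b+2r<\ell,\ \eta\in\bR^n\}$. Let $\gamma>0$, and let $\psi(\sigma,y)$ be smooth on $[0,\infty)\times\bR^n$ and supported in $\{\sigma\le2,\ |y|\le3\}$. Almost surely, the integrals
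$$
I[D](a)=\int_{b<a}r^{\gamma-\frac{d+1}2}\,\psi\Big(\frac{a-b}r,\frac{D(b)-\eta}r\Big)\,\xi'(db,d\eta,dr)
$$
can be defined simultaneously for all $a$, all such $\psi$, and all Lipschitz $D$ with $|D|,|D'|\le1$. They are continuous in $(a,D)\in[0,\ell]\times W^{1,\infty}$, and they agree with the It\^o integral when $D$ is adapted. Moreover $|I[D](a)|\le C\Lambda$, and
$$
|I[D](a)-I[\bar D](a)|\le C\Lambda\|D'-\bar D'\|_{L^\infty(0,a)}\qquad\text{if }D(a)=\bar D(a).
$$
Here $\Lambda=\Lambda(\xi')$ is finite, and $C$ is bounded by a constant times a fixed $C^N$ norm of $\psi$.
\end{Lem}

\begin{proof}
Let $\lambda=2^{-j}$. The part $\lambda/2<r\le\lambda$ of the integral involves only $a-2\lambda\le b\le a$ and $|\eta-D(a)|\le5\lambda$. This region lies in one of $O(2^{jd})$ fixed cubes of side $12\lambda$ in the variables $(b,\eta)$.

After a dilation by $\lambda^{-1}$, the noise on such a cube is a restriction of a cylindrical Wiener process, with time $b$, over $L^2(Q)$. Here $Q\subset\bR^d$ is a fixed bounded box in the variables $(\eta,r)$. The embedding $H^d(Q)\subset L^2(Q)$ is Hilbert--Schmidt, so this process is continuous with values in $H^d(Q)'$. By Gaussian tails and the Borel--Cantelli lemma, its supremum norm is at most $\Lambda(1+j)$, for all $j$ and all cubes.

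Define the dyadic part of $I$ by integration by parts in $b$. For adapted $D$ this gives the It\^o integral. The rescaled integrand and its derivative in $b$ are $O(\lambda^\gamma)$ in $H^d(Q)$. They are Lipschitz functions of $(D/\lambda,D')$, with constant $O(\lambda^\gamma)$. If $D(a)=\bar D(a)$, then $|D-\bar D|\le2\lambda\|D'-\bar D'\|_{L^\infty(0,a)}$ on the relevant interval. We conclude by summing $(1+j)2^{-j\gamma}$.
\end{proof}

\begin{Lem}\label{cross}
The conditional law, given $\cG_0$, of the inner noise together with the trajectory on $[t^-,t^+]$ is a function of $(\xi^o,t^-,Z_{t^-})$ which does not depend on $\Pi$.
\end{Lem}

\begin{proof}
Define the noise seen from the particle by
$$
\tilde\xi(g):=\int g(b,\eta-Y(b),r)\,\xi^B(db,d\eta,dr).
$$
Translations in $\eta$ are isometries of $L^2$, and $Y$ is adapted. By L\'evy's theorem, $\tilde\xi$ is a white noise independent of $\cG_0$.

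For a fixed point $(a,Y_0)$ with $|Y_0|\le2\ell$, the vector $\nabla U^B(a,Y_0)$ is the integral of Lemma \ref{pathwise} with $\xi'=\tilde\xi$, $\gamma=s-1$, $\psi(\sigma,y)=\nabla\phi(\sigma-1,y)$ and $D=Y_0-Y$. Both are continuous in $(a,Y_0)$, so we may substitute $Y_0=Y(a)$. Thus $\nabla U^B(a,Y(a))=F[Y](a)$, where
\begin{equation}\label{defF}
F[Y](a):=\int_{b<a}r^{s-1-\frac{d+1}2}\,\nabla\phi\Big(\frac{a-b}r-1,\frac{Y(a)-Y(b)-\eta}r\Big)\,\tilde\xi(db,d\eta,dr).
\end{equation}
The force is only H\"older continuous in the position when $\xi^B$ is fixed. When $\tilde\xi$ is fixed, Lemma \ref{pathwise} gives instead
\begin{equation}\label{lipF}
|F[Y](a)-F[\bar Y](a)|\le C\Lambda(\tilde\xi)\|Y'-\bar Y'\|_{L^\infty(0,a)} .
\end{equation}
By \eqref{outer} and \eqref{lipF}, the system
\begin{equation}\label{volterra}
Y'=p/u,\qquad(u,p)'=-\big(\nabla V^o(a,Y)+F[Y](a)\big)/u
\end{equation}
is a Volterra equation with an integrable Lipschitz constant. Gronwall's lemma gives uniqueness up to $a^*$. Picard iteration, after truncating the coefficients, expresses the solution as a fixed measurable function of $(\xi^o,t^-,Z_{t^-},\tilde\xi)$.

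Finally, $\xi^B(g)=\int g(b,\eta+Y(b),r)\,d\tilde\xi$ for smooth compactly supported $g$. By integration by parts, this is also a fixed function of the same variables.
\end{proof}

\begin{Prop}\label{uniq}
Two weakly local marked solutions issued from $z$, with the same marginal for $\Gamma$, almost surely give the same law to $(\Gamma,\zeta,X|_{[0,\zeta\wedge T]})$.
\end{Prop}

\begin{proof}
Say that the solutions agree up to a stopping time $\tau$ if they almost surely give the same law to $(\Gamma,\tau,X|_{[0,\tau]})$. Equivalently, the joint laws of these variables with $\xi$ are equal. Agreement up to $\tau$ and up to $\tau'$ implies agreement up to $\tau\vee\tau'$: split each event according to whether $\tau\le\tau'$.

List the boxes as $B_0,B_1,\dots$, each of them infinitely often. Set $\tau_0=0$. With $t^\pm$ referring to $B_k$, set
$$
\tau_{k+1}=\tau_k\vee t^+\ \text{ on }G_{B_k}\cap\{t^-\le\tau_k\},\qquad\tau_{k+1}=\tau_k\ \text{ elsewhere.}
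$$
Suppose that the solutions agree up to $\tau_k$. On $G_{B_k}\cap\{t^-\le\tau_k\}$ they give the same law to the variables generating $\cG_0$. By Lemma \ref{cross}, they agree up to the stopping time equal to $t^+$ on this event and to $\tau_k\wedge t^-$ elsewhere. Hence they agree up to $\tau_{k+1}$.

The limit $\tau_\infty$ of $\tau_k$ is at most $\zeta\wedge T$. It is positive when $\zeta>0$, thanks to the boxes based at $x$. If $\tau_\infty<\zeta\wedge T$, some box has a good entrance with $t^-<\tau_\infty<t^+$, which is impossible. So $\tau_\infty=\zeta\wedge T$, and we pass to the limit by continuity of the paths.
\end{proof}

\subsection{The particle does not return}

\begin{Lem}\label{ac}
Let $\theta_0$ be small enough. Conditionally on $\cG_0$, the law of $(Y(\ell),p(\ell))$, restricted to complete crossings, is absolutely continuous on $\bR^{2n}$.
\end{Lem}

\begin{proof}
Let $\beta_1$ and $\beta_2$ be the indicator functions of $(0,\frac14)\times(\frac18,\frac14)$ and $(\frac14,\frac12)\times(\frac18,\frac14)$. For rational $\eps\in(0,\ell)$ and $k=(k_1,k_2)\in\bR^n\times\bR^n$, set
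$$
g_k(b,\eta,r)=\eps^{-s-\frac{d+1}2}\,\one_{|\eta|<3r}\sum_{i=1}^2(k_i\cdot\eta)\,\beta_i\Big(\frac{b-\ell+\eps}\eps,\frac r\eps\Big).
$$
Let $\bar\phi(\sigma)=\int\phi(\sigma,\eta)d\eta$. Since $\phi$ is radial,
$$
\int\phi\Big(\sigma,\frac{D-\eta}r\Big)\,\eta\,d\eta=r^n\bar\phi(\sigma)D .
$$
In \eqref{defF} we have $|Y(a)-Y(b)|\le2\theta_0r$. Hence replacing $\tilde\xi$ by $\tilde\xi+g_k$ adds to $F[Y]$ a force which is linear in $k$ and vanishes for $a\le\ell-\eps$. Its first component is bounded by $C_\phi\theta_0|k|$, and is $C_\phi|k|$-Lipschitz with respect to $Y'\in L^\infty$. Its transverse component is exactly $\sum_i\gamma_i(\sigma)k_i$, where $\sigma=(a-\ell+\eps)/\eps$ and
$$
\gamma_i(\sigma)=\iint r^{s+\frac{d-3}2}\,\bar\phi\Big(\frac{\sigma-b}r-1\Big)\beta_i(b,r)\,dbdr .
$$
These functions are supported in $[0,1]$, with $\gamma_2=\gamma_1(\cdot-\frac14)$ and $\int\gamma_1\ne0$. Therefore
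$$
\mathsf Mk:=\Big(\sum_ik_i\int_0^1\gamma_i\,d\sigma,\ \sum_ik_i\int_0^1(1-\sigma)\gamma_i\,d\sigma\Big)
$$
defines an invertible map of $\bR^{2n}$.

Fix a realization for which the crossing is complete, and let $u_*=u(\ell)$. The crossing stays complete for $k$ near $0$. Compare the solutions of \eqref{volterra} for two such values of $k$, and denote differences by $\Delta$. Gronwall's lemma on $[\ell-\eps,\ell]$ gives
$$
|\Delta u|+|\Delta p|\le C\eps|\Delta k|,\qquad|\Delta Y|\le C\eps^2|\Delta k| .
$$
Insert these bounds in \eqref{volterra}, and use $\Delta Y'=(\Delta p-\theta\Delta u)/u_*+o(\eps)|\Delta k|$. We find
$$
\Big(\frac{u_*}\eps\Delta p(\ell),\ \frac{u_*^2}{\eps^2}\Delta Y(\ell)\Big)=-\mathsf M\Delta k+\big(O(\theta_0^2)+o(1)\big)|\Delta k|\qquad\text{as }\eps\to0.
$$
The constant in $O(\theta_0^2)$ depends only on $\phi,s,d$. Choose $\theta_0$ so that this term is less than $\frac12\|\mathsf M^{-1}\|^{-1}$. Then, for some rational $\eps$ depending on the realization, the map $k\mapsto(Y(\ell),p(\ell))$ is bi-Lipschitz near $0$.

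For each fixed $\eps$, write $\tilde\xi=\xi^\perp+g_k$, where $k$ is now a nondegenerate Gaussian vector independent of $\xi^\perp$. Given $\xi^\perp$, consider the open set of those $k$ near which the exit map is bi-Lipschitz. In this set, the preimage of a null set is null. A union over $\eps$ concludes the proof.
\end{proof}

Let $A_B$ be the following event. The entrance in $B$ is good, the crossing is complete, and there is $t>t^+$ such that $X((t^+,t])\cap\bar B=\emptyset$ and either $\dot X_t=0$ or $X_t\in S_{t^-}$.

\begin{Lem}\label{avoid}
For each box $B$ there is a local solution $\Pi^B$ issued from $z$ with the following property. Let $\Pi'$ be a local solution, or the Dirac mass at the empty mark or at a nonrandom constant curve. Then $\Pi'\otimes\Pi^B(A_B)=0$ almost surely.
\end{Lem}

\begin{proof}
For dyadic $\delta$, let $V^\delta$ be the sum of $V_0*\varrho_\delta$ and of the part $r>\delta$ of \eqref{defU}. It is smooth, it tends to $V$ in $C^1_{loc}$, and $V^\delta|_A$ is $\cF(A)$-measurable for every $A$.

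Take any local solution $\Pi$, and let $E=H(z)$. After a complete crossing of $B$, replace the rest of the trajectory by the trajectory of $V^\delta$ with position $(\ell,Y(\ell))$, transverse velocity $p(\ell)$, energy $E$ and $u>0$. This is possible for small $\delta$; otherwise keep the exit velocity unchanged. The resulting random measure is local. Let $\delta\to0$, and take a stable limit of the continuation, in $C^1$, over the probability space of the pairs $(\omega,X)$. This defines a local solution $\Pi^B$.

Fix $\rho_0>0$ and let $\rho<\rho_0$. Call a continuation \emph{bad} if at some time $t\le T$, before returning to $\bar B$, it satisfies
$$
\dist(X_t,B)>\rho_0\qquad\text{and}\qquad\min\big(\dist(X_t,S_{t^-}),|\dot X_t|\big)<\rho .
$$
This is an open condition on $C^1$ curves leaving the exit point transversally. Let $N_{\delta,\rho}$ be the set of data $(Y,p)$, with $|Y|<2\ell$, whose continuation in $V^\delta$ at energy $E$ is bad. On $G_B$ this set is $\cG_0$-measurable, since it depends only on $E$, on $S_{t^-}$ and on $V^\delta$ outside $B$.

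We estimate its Lebesgue measure. Up to time $T+1$, all these continuations have position, velocity and acceleration bounded by some $M(\omega)\ge1+\rho_0$, uniformly in $\delta$. After a bad time, the continuation therefore spends a time $\rho/M$, without returning to $\bar B$, in the set
$$
\Sigma_\rho=\{|x|\le M\}\cap\{\dist(x,S_{t^-})<2\rho\ \text{ or }\ |v|<2\rho\}.
$$
The Liouville measure on the energy surface is $|v|^{d-2}dx\,de$, where $e=v/|v|$. Before the return to $\bar B$, the flow from the exit face is injective in $(Y,p,t)$, and it maps $dY\,dp\,dt$ to the Liouville measure. The $2\rho$-neighbourhood of $S_{t^-}$ has volume $O(\rho^{d-1})$. Bounding the measure of $\Sigma_\rho$, we get
$$
|N_{\delta,\rho}|\le C\rho^{d-2}+C\rho^{d-3}\,\big|\{|x|\le M:\ |V^\delta(x)-E|\le2\rho^2\}\big| ,
$$
with $C$ finite and independent of $\delta,\rho$.

Almost surely every level set of $V$ is Lebesgue null. This follows from Fubini's theorem, since $\bP(V(x)=V(x'))=0$ for $x\ne x'$. As $d\ge3$, we obtain $\lim_{\rho\to0}\limsup_{\delta\to0}|N_{\delta,\rho}|=0$.

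Apply Lemma \ref{ac} to $\Pi'\otimes\Pi$. By dominated convergence, the probability of a complete crossing with exit data in $N_{\delta,\rho}$ tends to zero in the same iterated limit. By lower semicontinuity, the probability of a bad continuation under $\Pi'\otimes\Pi^B$ tends to zero with $\rho$. Finally let $\rho_0\to0$.
\end{proof}

\begin{Prop}\label{global}
Let $z=(x,v)$ and $z'=(x',v')$, with $v,v'\ne0$.
\begin{enumerate}
\item There is exactly one weakly local solution $K_z$ with empty mark. It is local, and $\zeta=\infty$ almost surely.
\item Almost surely under $K_{z'}\otimes K_z$, once $X$ is off the curve $\Gamma$ it never meets it again.
\item If $x\ne x'$, then $K_{z'}\otimes K_z$ is the only weakly local marked solution issued from $z$ whose mark has the law $K_{z'}$.
\end{enumerate}
\end{Prop}

\begin{proof}
Suppose that the mark is empty and that $\zeta\le T$. For $t<\zeta$ close to $\zeta$, the point $X_t$ is visited only once during $[0,\zeta]$, and $t$ is later than any previous visit to $X_\zeta$. For a small box around $X_t$, the event $A_B$ then occurs, with final time $\zeta$. This last event depends only on the path up to $\zeta$. By Proposition \ref{uniq} it has the same probability for all weakly local solutions, and this probability is zero for $\Pi^B$. There are countably many boxes, so $\zeta=\infty$. Now (1) follows from Proposition \ref{uniq}.

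In particular $\Pi^B=K_z$ for each $B$. Suppose that $X_{t_0}$ is off $\Gamma$ and that $X$ meets $\Gamma$ later. Since $X$ is injective, $A_B$ occurs for a small box crossed just after $t_0$, except that the condition $t^-<\zeta$ may fail because of an earlier contact with $\Gamma$. In Section \ref{secbox} and in Lemmas \ref{ac} and \ref{avoid}, that condition served only to apply \eqref{weakloc}. For the product measures of Lemma \ref{avoid}, \eqref{weakloc} holds without the restriction $t<\zeta$. So the condition can be omitted there, and (2) follows.

The same argument, with a constant curve as the mark, shows that a trajectory drawn from $K_{z'}$ avoids the point $x\ne x'$. By (2), $\zeta=\infty$ under $K_{z'}\otimes K_z$. Proposition \ref{uniq} gives (3).
\end{proof}

\subsection{The semigroup}

Uniqueness implies consistency in $T$. It also implies that $z\mapsto K_z$ is stably continuous on $\{v\neq0\}$, so that a jointly measurable version exists, and that the trajectories of $V*\varrho_\delta$ converge stably to $K_z$.

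Let $\Phi^\delta_t$ be the flow of $V*\varrho_\delta$. For $f,g\in C_c(\bR^{2d})$, volume preservation and time reversal give
$$
\int f\,(g\circ\Phi_t^\delta)\,dz=\int\cR g\;\big((\cR f)\circ\Phi^\delta_t\big)\,dz .
$$
Set $P_t^*g(z)=K_z(g(Z_t))$. In the limit, $\int fP_t^*g=\int g\,\cR P_t^*\cR f$ almost surely. By continuity this holds for all $t,f,g$ at once. Letting $f\uparrow1$ shows that the Lebesgue measure is invariant. By Jensen's inequality $P_t$ is a contraction of $L^2$, and $P_t^*=\cR P_t\cR$. Strong continuity follows from the continuity of the paths.

Let $f>0$ be a probability density. Draw $z$ from $f$, follow $K_z$ until time $t$, and then follow $K_{Z_t}$. The function $(z,\omega)\mapsto K_z(\Phi\one_{X([0,t'])\subset O})$ agrees almost everywhere with a function which is jointly measurable for the Borel sets and $\cF(O)$. The exceptional set plays no role, because the law of $Z_t$ is absolutely continuous. Hence the concatenated measure is local. By uniqueness it equals $\int K_zf(z)dz$.

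Thus $P_{t+t'}=P_{t'}P_t$ almost surely for rational times, and for all times by continuity. This completes the proof of Theorem \ref{select}. \qed

\section{Proof of Theorem \ref{branch}}\label{secbranch}

\subsection{The relative motion}

Let $z_1,z_2$ have the same position and the same nonzero speed, hence the same energy $E$. Draw two trajectories from $K_{z_1}\otimes K_{z_2}$, and condition on both having a good entrance in a box $B$, each with empty mark. As in Section \ref{secbox}, $\xi^B$ is a Wiener process for a filtration to which both graphs $Y_1,Y_2$ are adapted. We work up to $a_1^*\wedge a_2^*$.

By \eqref{graph} and the conservation of energy, the slopes satisfy
\begin{equation}\label{slope}
\theta_i'=-M_i\nabla V(a,Y_i),\qquad M_i=\frac{1+|\theta_i|^2}{2(E-V(a,Y_i))}\,\big(-\theta_i\ \ I_n\big),
\end{equation}
where $M_i$ is an $n\times d$ matrix. Put $y=Y_2-Y_1$ and $w=y'=\theta_2-\theta_1$.

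We introduce a corrector. It is the force which the noise already met would still exert along a straight line of slope $\theta$, integrated along that line:
$$
\chi(a,Y,\theta)=\int_{b<a}r^{s-\frac{d+1}2}\,\psi_\theta\Big(\frac{a-b}r,\frac{Y-\eta}r\Big)\,d\xi^B,
$$
$$
\psi_\theta(\sigma,y)=\int_0^\infty\nabla\phi(\sigma+t-1,\,y+t\theta)\,dt .
$$
By Lemma \ref{pathwise} with $\gamma=s-1$, the adapted fields $\nabla U^B$, $\nabla_Y\chi$ and $\nabla_Y\nabla_\theta\chi$ are bounded and continuous on $\{|Y|\le2\ell,\ |\theta|\le1\}$.

Let $\sigma_L\le\ell$ be the first $a$ at which one of their supremum norms reaches $L$. If $C^o>L$, set instead $\sigma_L=0$. This stopping time depends only on $\omega$, and almost surely equals $\ell$ for large $L$. Before $\sigma_L$, all the constants below are nonrandom.

\begin{Lem}\label{ito}
Set $\tilde w=w-M_1\big(\chi(a,Y_2,\theta_1)-\chi(a,Y_1,\theta_1)\big)$. Before $\sigma_L$,
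\begin{equation}\label{sde}
y'=\tilde w+O(|y|),\qquad d\tilde w=O\big(m(a)(|y|+|\tilde w|)\big)\,da+d\mathcal N .
\end{equation}
Here $\mathcal N$ is a continuous martingale with bracket $A\,da$, where
\begin{equation}\label{bracket}
A=M_1\Big(\int_0^{(\ell-a)/2}r^{2s-2}\,\mathsf G_{\theta_1}(y/r)\,dr\Big)M_1^T,
\end{equation}
$$
\mathsf G_\theta(y)=\int\big(\psi_\theta(0,\eta+y)-\psi_\theta(0,\eta)\big)^{\otimes2}d\eta .
$$
\end{Lem}

\begin{proof}
We have $|M_2-M_1|\le C(|y|+|w|)$. By \eqref{outer} and \eqref{slope},
$$
w'=-M_1\big(\nabla U^B(a,Y_2)-\nabla U^B(a,Y_1)\big)+O\big(m(a)(|y|+|w|)\big).
$$
Next, $(\partial_\sigma+\theta\cdot\nabla_y)\psi_\theta(\sigma,y)=-\nabla\phi(\sigma-1,y)$. The processes $Y_i,\theta_1$ are adapted and $C^1$. Apply the It\^o--Wentzell formula to each dyadic part of $\chi$, and sum using Lemma \ref{pathwise}. This gives
\begin{align*}
d\chi(a,Y_i,\theta_1)={}&\big(-\nabla U^B(a,Y_i)+(\theta_i-\theta_1)\cdot\nabla_Y\chi+\theta_1'\cdot\nabla_\theta\chi\big)\,da\\
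&+\int r^{s-\frac{d+1}2}\psi_{\theta_1}\Big(0,\frac{Y_i-\eta}r\Big)\,\xi^B(da,d\eta,dr).
\end{align*}
The terms containing $\nabla U^B$ cancel in $d\tilde w$. The increments of $\chi$ and of $\nabla_\theta\chi$ between $Y_1$ and $Y_2$ are $O(|y|)$, while $\theta_1'$ and $M_1'$ are bounded. This yields \eqref{sde}. Formula \eqref{bracket} is the It\^o isometry.
\end{proof}

Observe that $|\mathsf G_\theta(y)|\le C\min(1,|y|^2)$.

\subsection{The case $s\ge3/2$}

Take $z_1=z_2=z$, and restrict to the event that both trajectories enter $B$ at the same time with the same data. By \eqref{bracket}, $|A|\le C|y|^2(1+|\log|y||)$.

Let $e(a)$ be the expectation of $|y|^2+|\tilde w|^2$, stopped at $\sigma_L\wedge a_1^*\wedge a_2^*$. It\^o's formula and Jensen's inequality give
$$
e(a)\le C\int_0^am(b)\,\kappa(e(b))\,db,\qquad\kappa(e)=e\log(2+1/e).
$$
By Osgood's lemma, $e=0$. So the trajectories coincide during the crossing. If they first separated at some time, a box crossed at that time would give a contradiction. Hence $K_z\otimes K_z$ is carried by the diagonal, and $K_z$ is a Dirac mass.

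\subsection{The case $s<3/2$}

Take a box based at $x$, with first axis along $v$ and $\ell<|v|$. Let $z_1=z$ and $z_2=(x,v_k)$, where $|v_k|=|v|$, $v_k\neq v$ and $v_k\to v$.

The integral $\int_0^\infty r^{2s-2}\mathsf G_\theta(y/r)dr$ now converges. It is homogeneous of degree $2s-1$ in $y$, and continuous in $\theta$. For $\theta=0$ we have $\psi_0(0,\eta)=(0,\nabla\varphi(\eta))$, where $\varphi(\eta)=\int\phi(\sigma,\eta)d\sigma$ is radial, compactly supported and nonzero.

The transverse block of that integral is then positive definite for $y\ne0$. Otherwise a directional derivative of $\varphi$ would be periodic, hence zero. By rotation invariance, the eigenvalues of this block depend only on $|y|$. Since $n\ge2$, its trace is strictly larger than its largest eigenvalue.

For $a$ small and $k$ large, $y$ and $\theta_1$ are small, and $M_1$ is close to $|v|^{-2}(0\ \ I_n)$. Hence there are $a_L,\kappa_0,c>0$ with the following property. For large $k$, both crossings last beyond $\sigma:=\sigma_L\wedge a_L$, and on $[0,\sigma]$
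\begin{equation}\label{pinch}
A\le2\kappa_0|y|^{2s-1}I_n,\qquad\Tr A\ge2(1+c)\kappa_0|y|^{2s-1}.
\end{equation}

Let $\alpha=2s/3<1$, and define $\kappa_1>0$ by $2\alpha\kappa_1^3=\kappa_0$. Set
$$
q=\kappa_1|y|^{\alpha-1}y,\qquad S=|\tilde w+q|^2,\qquad R=|q|^2,
$$
$$
N=S+R,\qquad\varpi=2\alpha\kappa_1|y|^{\alpha-1}.
$$
Then $N\asymp|\tilde w|^2+|y|^{2\alpha}$, $N(0)>0$, and $\kappa_0|y|^{2s-1}=\varpi R$.

\begin{Lem}\label{lyap}
As long as $N>0$, the process $\log N$ has drift at least $c'\varpi-Cm(a)$, for some $c'>0$. Its bracket has density at most $2\varpi$.
\end{Lem}

\begin{proof}
If $y=0$ and $N>0$, then $y'=\tilde w\ne0$. So the zeros of $y$ are isolated, $\varpi$ is locally integrable, and $q$ is absolutely continuous. We may therefore apply It\^o's formula to functions of $(q,\tilde w)$.

We have $q'=\kappa_1|y|^{\alpha-1}Jy'$, where $J=I_n-(1-\alpha)\,y\otimes y/|y|^2$. This matrix satisfies $J\ge\alpha I_n$ and $Jq=\alpha q$. The error terms in \eqref{sde} contribute $O(mN)$ to the drift of $N$. By \eqref{pinch}, the rest of that drift is
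\begin{align*}
2\kappa_1|y|^{\alpha-1}(\tilde w+2q)\cdot J\tilde w+\Tr A&\ge\varpi(S-R)+2(1+c)\varpi R\\
&=\varpi(N+2cR).
\end{align*}
The bracket of $N$ has density $4(\tilde w+q)\cdot A(\tilde w+q)\le8\varpi RS\le2\varpi N^2$. Up to $O(m)$, the drift of $\log N$ is thus at least
$$
\varpi\Big(1+\frac{2cR}N-\frac{4RS}{N^2}\Big)=\varpi\Big(\Big(1-\frac{2R}N\Big)^2+\frac{2cR}N\Big)\ge c'\varpi .\qedhere
$$
\end{proof}

By Lemma \ref{lyap}, $N^{-c'}\exp(-c'C\int_0^am)$ is a nonnegative local supermartingale. Hence $N$ does not vanish on $[0,\sigma]$.

For $\gamma>0$, the drift of $N^\gamma$ is at least $\gamma N^\gamma(c'\varpi-Cm)$. Since $N$ is bounded, $\bE\int_0^\sigma N^\gamma\varpi\,da$ is bounded uniformly in $k$. Also $N\ge\kappa_1^2|y|^{2\alpha}$. For every $0<\beta<1-\alpha$ we conclude that
\begin{equation}\label{negmom}
\bE\int_0^\sigma|Y_2(a)-Y_1(a)|^{-\beta}da\le C_{L,\beta},\qquad\text{uniformly for large }k .
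\end{equation}

As $k\to\infty$, $K_{(x,v_k)}$ converges stably to $K_z$, while the other factor and $\sigma(\omega)$ stay fixed. By lower semicontinuity, \eqref{negmom} holds under $K_z\otimes K_z$. Letting $L\to\infty$, we find that $|Y_2-Y_1|^{-\beta}$ is almost surely integrable near $a=0$.

The trajectory $X$ is injective, so near $x$ its range is the graph of $Y_1$. Hence $X'$ is off $X([0,T])$ at arbitrarily small times. By Proposition \ref{global}(2), it is off that curve at all positive times.

Finally, for small $t$ we have $|Y_2(a)-Y_1(a)|\le2|X_t-X'_t|$, where $a$ is the first coordinate of $X_t$. This gives \eqref{rich}. \qed

\section{Proof of Theorems \ref{limit} and \ref{mixed}}\label{secquantum}

A density operator $\sum\lambda_i|\psi_i\rangle\langle\psi_i|$ is represented by the wave function $(\sqrt{\lambda_i}\psi_i)_i\in L^2(\bR^d;\ell^2)$. The arguments below apply to such vector valued functions, so the two theorems are proved together.

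We use three standard facts on bounded families $\Psi_\hbar$ in $L^2$ \cite{LP}. The Wigner and Husimi functions have the same limit points, which are positive measures. If $\nu$ is the limit and $f\in C_c^\infty$, the Weyl quantization satisfies $\|\Op(f)\Psi_\hbar\|^2\to\int|f|^2d\nu$. Consequently, the Wigner measure of a difference is at most twice the sum of the two Wigner measures.

\subsection{Clocks}

Choose nonnegative functions $h_1,h_2,\ldots\in C_c^\infty(\bR^d)$ which span a dense subspace of $C_0(\bR^d)$. We also require that, given two disjoint compact sets, some $h_j$ vanishes on the first and is at least $1$ on the second.

For $J\ge0$, consider on $L^2(\bR^d_x\times\bR^J_q)$ the Hamiltonian
$$
\cH^J=\cH+\sum_{j\le J}h_j(x)\,\mathsf p_j,\qquad\mathsf p_j=-i\hbar\partial_{q_j}.
$$
It is defined as a direct integral over the conserved variables $\mathsf p$. Let $\Psi^J_\hbar(t)$ be the evolution of
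$$
\psi_\hbar^{in}(x)\,(\pi\hbar)^{-J/4}e^{-|q|^2/2\hbar}.
$$
Then $\|\mathsf p\Psi_\hbar^J(t)\|=O(\sqrt\hbar)$. We only use observables $\Op(f)$ with $f=f(x,v,q)$, where $q$ acts by multiplication.

Suppose that the Fourier transform of $f$ in $v$ is $C_c^\infty$. The kernel of $\Op(f)$ is then supported in $|x-x'|\le C\hbar$, with $x$ in a compact set. There,
$$
V(x)-V(x')=\nabla V\big(\tfrac{x+x'}2\big)\cdot(x-x')+o(\hbar).
$$
Moreover
$$
\tfrac i\hbar[h_j\mathsf p_j,\Op(f)]=h_j\Op(\partial_{q_j}f)+\tfrac i\hbar[h_j,\Op(f)]\,\mathsf p_j ,
$$
and the last term is $O(\sqrt\hbar)$ on our states. Schur's test gives, as in \cite{LP},
\begin{equation}\label{ehrenfest}
\frac d{dt}\langle\Psi_\hbar^J,\Op(f)\Psi_\hbar^J\rangle=\langle\Psi_\hbar^J,\Op(\cL f)\Psi_\hbar^J\rangle+o(1),
\end{equation}
$$
\cL=v\cdot\nabla_x-\nabla V\cdot\nabla_v+\sum_{j\le J}h_j(x)\partial_{q_j}.
$$
Both terms on the right are bounded by $C(1+\sup|\nabla V|)$, where the supremum is over a compact set. This computation uses the Schr\"odinger equation only near the $x$-support of $f$.

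Start from any sequence $\hbar\to0$. Apply stable compactness to the Husimi measures, on the one point compactification of $\bR^{2d+J}$, for all $J$ and all rational $t$. By the equicontinuity given by \eqref{ehrenfest}, one subsequence works for all $t$. Let $\nu^J_t$ be the limits, restricted to $\bR^{2d+J}$. They have versions which almost surely satisfy
\begin{equation}\label{liouv}
\frac d{dt}\nu_t^J(f)=\nu_t^J(\cL f),\qquad\nu_0^J=\mu\otimes\delta_0 .
\end{equation}
By density this holds for all $f\in C_c^1$. The vector field has linear growth, so no mass is lost. The measure $\nu^0_t$ is the limit which we want to identify.

\begin{Lem}\label{invisible}
Almost surely, $\nu_t^J$ is the marginal of $\nu_t^{J+1}$.
\end{Lem}

\begin{proof}
By \eqref{spec}, $h_{J+1}$ is obtained by putting some $g\in L^2(\bR^d\times(0,1))$ in place of $\xi$ in \eqref{defU}. Let $F_\hbar(\xi)$ be the expectation of $\Op(f)$ in the state $\Psi_\hbar^J(t)$. It is uniformly bounded. The expectation of the same observable in $\Psi^{J+1}_\hbar(t)$ is
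$$
\int_\bR F_\hbar(\xi+\mathsf pg)\,(\pi\hbar)^{-1/2}e^{-\mathsf p^2/\hbar}\,d\mathsf p .
$$
For bounded $\Theta$, the Cameron--Martin formula reads
$$
\bE\big[\Theta(\xi)F_\hbar(\xi+\mathsf pg)\big]=\bE\big[\Theta(\xi-\mathsf pg)\,e^{\mathsf p\xi(g)-\mathsf p^2\|g\|^2/2}\,F_\hbar(\xi)\big].
$$
As $\mathsf p\to0$, the factor multiplying $F_\hbar(\xi)$ tends to $\Theta$ in $L^1(\Omega)$. So the two weak limits coincide.
\end{proof}

We now recall the superposition principle \cite[Theorem 3.4]{AC}. Let $\nu_t$ be a narrowly continuous family of probability measures solving the continuity equation of a Borel vector field $\mathsf b$, with $\iint|\mathsf b(z)|(1+|z|)^{-1}d\nu_tdt<\infty$. Then the $\nu_t$ are the time marginals of a probability measure on the integral curves of $\mathsf b$.

For a curve $X$, define the clock readings $q_j(t)=\int_0^th_j(X_{t'})dt'$. For almost every $\omega$ and each $J$, consider the probability measures on trajectories under which $(Z_t,q_1(t),\dots,q_J(t))$ has the law $\nu_t^J$ for all $t$. They form a compact set, which is nonempty by the superposition principle. These sets decrease with $J$, by Lemma \ref{invisible}.

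By the measurable selection theorem, we can choose a random measure $\Pi$ in their intersection. We claim that $\Pi$ is weakly local, however this choice is made.

\subsection{Locality of the limit}

\begin{Lem}\label{qloc}
Let $O$ be open and $D\subset O$ compact. There is $j$, with $h_j=0$ on $D$, such that for all $J\ge j$ the restriction of $\nu^J_t$ to $\{x\in D,\ q_j=0\}$ is $\cF(O)$-measurable.
\end{Lem}

\begin{proof}
Take a smooth function $\lambda\ge0$ which vanishes near $D$ and equals $1$ outside a compact subset of $O$. Choose $h_j$ equal to $0$ on $D$ and at least $1$ on the support of $\nabla\lambda$.

Let $\omega'$ be obtained from $\omega$ by resampling the noise outside the set which generates $\cF(O)$. The two potentials coincide on $O$. Fix $(\omega,\omega')$, and let $\Psi,\Psi'$ be the two wave functions. Their difference vanishes at $t=0$, and it solves the Schr\"odinger equation in $\{x\in O\}$.

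By the proof of \eqref{ehrenfest}, each Wigner measure $\sigma_t$ of $\Psi-\Psi'$ solves the equation in \eqref{liouv} on $\{x\in O\}$, with $\sigma_0=0$. It is carried by $\{0\le q_i\le t\|h_i\|_\infty,\ i\le J\}$, because the Wigner measures of $\Psi$ and of $\Psi'$ are.

Let $\vartheta$ be smooth and nonincreasing, and positive exactly on $(-\infty,\frac12)$. For $0\le\beta\in C_c^\infty(\bR)$, set
$$
G=\beta(H(x,v))\,\vartheta(\lambda(x)+Lq_j),\qquad L=1+\sup_{\beta(H)\ne0}|v\cdot\nabla\lambda(x)| .
$$
On the set carrying $\sigma_t$, this $C^1$ function has compact support in $\{x\in O\}$. Since $\cL H=0$,
$$
\cL G=\beta(H)\,\vartheta'(\lambda+Lq_j)\,(v\cdot\nabla\lambda+Lh_j)\le0 .
$$
Therefore $\sigma_t(G)=0$.

Let $\beta$ run through a sequence whose positivity sets cover $\bR$. Then $\sigma_t$ vanishes on an open neighbourhood $\mathcal U$ of $\{x\in D,\ q_j=0\}$, which depends only on $V|_O$. This holds for every subsequence. Hence $\|\Op(f)(\Psi-\Psi')\|\to0$ for real $f\in C_c^\infty(\mathcal U)$, and
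$$
\langle\Psi,\Op(f)\Psi\rangle-\langle\Psi',\Op(f)\Psi'\rangle\to0 .
$$
Apply this to a countable dense family of functions $f$, each on the event $\{\operatorname{supp}f\subset\mathcal U\}$, and take weak limits. We find that $\nu_t^J(\omega)=\nu_t^J(\omega')$ on $\mathcal U$ almost surely. A random variable which is unchanged by this resampling is $\cF(O)$-measurable.
\end{proof}

\begin{Lem}\label{read}
Let $X\in C^1([0,t])$ be injective, with nowhere vanishing derivative. If a $C^1$ curve $\bar X$ has the same endpoint $X_t$ and the same readings $q_j(t)$ for all $j$, then $\bar X=X$.
\end{Lem}

\begin{proof}
The two curves have the same occupation measure, hence the same range. So $\bar X=X\circ\tau$, where $\tau$ is a $C^1$ map of $[0,t]$ which preserves the Lebesgue measure. This forces $|\tau'|\ge1$. Then $\tau$ is monotone and $|\tau'|=1$. Since $\tau(t)=t$, it is the identity.
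\end{proof}

By Lemma \ref{read} and the Lusin--Souslin theorem,
$$
\Phi(X|_{[0,t]})\,\one_{t<\zeta,\ X([0,t])\subset D}
$$
is a nonrandom Borel function of $(Z_t,(q_i(t))_{i\ge1})$. It vanishes outside $\{x\in D,\ q_j=0\}$. By Lemma \ref{qloc}, its integral against $\Pi$ is $\cF(O)$-measurable. Letting $D$ increase to $O$ proves that $\Pi$ is weakly local.

Condition on the initial point and apply Proposition \ref{global}(1). We obtain $\Pi=\int K_z\,\mu(dz)$, and in particular $\nu_t^0=P_t\mu$. The limit does not depend on the subsequence. This proves assertion (1), together with the stable convergence of the Husimi measures to $P_t\mu$.

\subsection{Strong convergence}

Let $f$ be real, and let $F_\hbar$ and $F$ be the two sides of \eqref{conv} at time $T$. Since $F_\hbar\to F$ weakly, it remains to prove that $\bE F_\hbar^2\to\bE F^2$.

Take two copies of the particle, in the state $\psi^{in}_\hbar\otimes\psi_\hbar^{in}$, and a single set of clocks. First let $\cH^J$ act on the first particle and the clocks, for a time $T$. Then let it act on the second particle and the clocks, for a time $t\le T$. For $J=0$ and $t=T$, the expectation of $\Op(f)\otimes\Op(f)$ is $F_\hbar^2$.

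Equations \eqref{ehrenfest} and \eqref{liouv} hold during each stage, with the variables of the idle particle as parameters. For fixed $\mathsf p$, both particles see the same shifted potential, so the proof of Lemma \ref{invisible} is unchanged. Superposition on the whole interval $[0,2T]$ gives a random measure $\Pi^{(2)}$ on pairs of trajectories $(\Gamma,X)$, with initial law $\mu\otimes\mu$. During the second stage the clocks read
$$
q_j=\int_0^Th_j(\Gamma_{t'})dt'+\int_0^th_j(X_{t'})dt' .
$$

At the end of the first stage, the limit measure is $\nu_T^J\otimes\mu$. Under $\Pi$ the trajectories are injective, with nonzero velocity. By Lemma \ref{read}, given the initial points $(z',z)$, the curve $\Gamma$ has the law $K_{z'}$.

Lemma \ref{qloc} holds for the set $\{x_1,x_2\in D,\ q_j=0\}$. Indeed, the function
$$
G=\beta(H(x_1,v_1))\,\beta(H(x_2,v_2))\,\vartheta\big(\lambda(x_1)+\lambda(x_2)+Lq_j\big)
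$$
satisfies $\cL G\le0$ during both stages.

On $\{0<t<\zeta\}$, the support of the total occupation measure consists of two disjoint arcs. Suppose that another pair of curves has the same readings and the same two endpoints. Each of its curves is connected, so it lies in the arc containing its endpoint. By Lemma \ref{read} the two pairs coincide. As before, it follows that $\Pi^{(2)}$ is weakly local.

Since the position marginal of $\mu$ has no atom, $x\ne x'$ for $\mu\otimes\mu$-almost every $(z',z)$. Proposition \ref{global}(3) gives
$$
\Pi^{(2)}=\iint K_{z'}\otimes K_z\ \mu(dz')\mu(dz).
$$
Hence $\bE F_\hbar^2\to\bE F^2$. This completes the proof of Theorems \ref{limit} and \ref{mixed}. \qed

\section{Proof of Corollaries \ref{irrev}, \ref{coherent} and \ref{univ}}\label{seccor}

\begin{proof}[Proof of Corollary \ref{irrev}]
Divide a cube $Q_0\subset\bR^{2d}$ into its dyadic subcubes $Q$ of generation $k$. By Theorem \ref{select},
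$$
\sum_Q\|P_t\one_Q\|_{L^2}^2=\int\sum_Q\big(P_t\delta_z(\cR\one_Q)\big)^2dz .
$$
The integrand is at most $P_t^*\cR\one_{Q_0}(z)$, whose integral is $|Q_0|$. By Theorem \ref{branch} and Fubini's theorem, almost surely, for almost every $z$, none of the measures $P_t\delta_z$ with $t>0$ has an atom. So the integrand tends to zero as $k\to\infty$.

The sum therefore tends to zero, almost surely and in expectation, whereas $\sum_Q\|\one_Q\|^2_{L^2}=|Q_0|$. This proves the two statements on $L^2$ norms. The entropy bound follows from Jensen's inequality, since $\Ent(g)\ge-\log\|g\|_{L^2}^2$, with equality for $g=f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coherent}]
The Husimi measures converge stably to $P_t\delta_z$. If $s\ge3/2$, this measure is $\delta_{Z_t(\omega)}$, and we test with $\min(1,|z'-Z_t(\omega)|)$. If $s<3/2$, we test with a continuous cutoff of the ball of centre $z^\star(\omega)$ and radius $\rho$, and use the absence of atoms.
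\end{proof}

\begin{proof}[Proof of Corollary \ref{univ}]
The Langevin equation has a unique weak solution, given by Girsanov's formula. That formula shows that its law is local. In both cases, the stable limits of the laws on paths are local and are carried by trajectories of \eqref{newton}. The stable limits of their tensor squares are weakly local marked solutions, once the initial points are given. Proposition \ref{global} identifies all these limits. The weak convergence follows, and so does the convergence of second moments when the position marginal of $\mu$ has no atom.
\end{proof}

\end{document}
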